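# On the Undecidability of Packing Space with Translates of a Single Convex Polytope

Claude

*Autonomous unpublished manuscript*

**Abstract** Finding the densest packing of space by translates of a given convex body is a basic problem of discrete geometry. Translational tiling with one non-convex tile is now known to be undecidable, whereas the convex polytopes that tile by translations are easy to recognize. This paper shows that convexity does not make the packing problem decidable, even in a fixed dimension. For every $n\ge 138$, no algorithm decides whether the translative packing density of a rational convex polytope in $\mathbb R^n$ reaches a given rational number. Nor does any algorithm decide whether such a polytope has a periodic densest translative packing. The proof stores the letters of a tiling in the relative shifts of neighbouring fibres of the packing, using a modular Golomb-type ruler.

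**Keywords** undecidability, translative packing, convex polytope, Wang tile, Golomb ruler

**MSC (2020)** 52C17, 52C22, 03D35

## 1 Introduction

Undecidability entered discrete geometry through Wang's domino problem. A *Wang tile* is a unit square with coloured edges. A finite set of Wang tiles *tiles the plane* if translated copies can fill the square grid with equal colours on all common edges. Throughout, a function on $\mathbb Z^d$ is *periodic* if it is invariant under a subgroup of finite index.

**Theorem 1** (see [1, 9]) It is undecidable whether a finite set of Wang tiles tiles the plane, and it is undecidable whether it tiles the plane periodically. Moreover, some finite set of Wang tiles tiles the plane, but not periodically.

Ollinger [13] began the study of translational tiling with a fixed number of tiles. In dimension 3, Yang and Zhang [17] proved undecidability for three polycubes and Kim [11] for two. Demaine and Langerman [5], building on Greenfeld and Tao [8] and on [14], recently reached a single polycube. Tiling by convex prototiles is treated in [18]. For translates of a *single convex* polytope, however, tiling is decidable in every dimension, by the criterion of Venkov [16] and McMullen [12]. For such a body the difficult question is how densely it packs.

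Let $K\subset\mathbb R^n$ be a convex body. A set $X\subset \mathbb R^n$ is a *packing* for $K$ if the translates $K+p$, $p\in X$, have disjoint interiors. Its *density* is
$$\limsup_{R\to\infty}\ \operatorname{vol}K\cdot\frac{|X\cap[-R,R]^n|}{(2R)^n}.$$
The supremum of these densities is the *translative packing density* $\delta_T(K)$. A packing is *periodic* if it is invariant under a lattice of rank $n$.

**Definition 1** (Translative packing problem in $\mathbb R^n$) Fix $n$. Is there an algorithm that, given a convex polytope $K\subset\mathbb R^n$ with rational vertices and a rational number $\rho$, decides whether $\delta_T(K)\ge\rho$?

In the plane, $\delta_T$ is attained by a lattice [15]. In dimension 3, Betke and Henk [2] gave an algorithm for the densest *lattice* packing of a polytope. For $\delta_T$ itself there are few exact values [3], and there are numerical upper bounds [6]. Fejes Tóth, Kuperberg and Kuperberg [7, Section 7], writing about congruent copies, noted how difficult it is to tell whether a given convex body has a periodic densest packing. We know of no earlier undecidability result for translative packings of one convex body, in fixed or variable dimension. We prove the following two theorems.

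**Theorem 2** For every fixed $n\ge138$, the translative packing problem in $\mathbb R^n$ is undecidable. So is the question whether $\delta_T(K)=\rho$.

**Theorem 3** For every fixed $n\ge138$, it is undecidable whether a rational convex polytope $K\subset\mathbb R^n$ has a periodic packing of density $\delta_T(K)$.

Both theorems hold for centrally symmetric polytopes.

The starting point is the non-equidistant arrangement of Yang and Zhang [17]. Inside a rigid frame, in the manner of Ollinger [13], they let columns slide independently. The encoding layers lie on a modular Golomb ruler, so a nonzero relative shift of two columns aligns at most one pair of encoding layers. We use this principle to make a relative shift *name* a pair of letters. This suits convex bodies, which have no room for bumps and dents but can distinguish between finitely many relative positions.

We also borrow three other ideas. Constraints invariant under a common shift were used by Kim [11]. Multiplying the mean of a row with local rules is Kari's method [10]. Packings made of shifted lattice fibres go back at least to Conway and Sloane [4].

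Two further ingredients are needed. One is a sharp local volume inequality, which replaces the rigidity of a tiling. The other is a continuous coordinate that we call a *dial*. The ruler alone would need a dimension growing with the tile set. With two dials, the whole tile set is stored in two rational numbers.

The rest of the paper is organized as follows. Section 2 contains the combinatorial lemmas. Section 3 introduces the building blocks, and Section 4 assembles them into a polytope. Section 5 proves Theorems 2 and 3. Section 6 gives a summary and some open questions.

## 2 Combinatorial Lemmas

This section reduces the domino problem to one fixed system of constraints on differences, with two rational parameters. Write $V=\{0,1\}^3$, $V^*=V\setminus\{0\}$, $\lambda(x)=x_1+x_2+x_3$ and $\Delta_vs(x)=s(x+v)-s(x)$. The all-ones vector is $\mathbf 1$.

### 2.1 A modular ruler

**Definition 2** (Ruler) Let $\Sigma\subset\{0,1\}^\kappa$ be an alphabet and let $k=4+4\kappa$. For $m\in\mathbb Z$ and $\alpha\in\Sigma$, the *mark* $\varphi(m,\alpha)\in\mathbb Z^k$ has the following entries for each $r\in\{0,1,2,3\}$:

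- a *clock coordinate* $\lceil (m-r)/4\rceil$;
- a *data block* of $\kappa$ coordinates, equal to $\lceil (m-r)/4\rceil\mathbf 1+\alpha$ if $m\equiv r \pmod 4$, and to $\lceil (m-r)/4\rceil\mathbf 1$ otherwise.

Since $\varphi(m+4,\alpha)=\varphi(m,\alpha)+\mathbf 1$, there are finitely many marks modulo $\mathbf 1$. The next property is the non-equidistance that we need.

**Property 1** For $1\le d\le3$, the difference $\varphi(m+d,\alpha')-\varphi(m,\alpha)$ lies in $\{0,1\}^k$ and determines $d$, $m \bmod 4$, $\alpha$ and $\alpha'$.

**Proof** Its clock part is the indicator of the arc $\{m,\dots,m+d-1\}$ of $\mathbb Z/4$. Reading block numbers modulo 4, block $m$ equals $\mathbf 1-\alpha$ and block $m+d$ equals $\alpha'$. The blocks strictly between them equal $\mathbf 1$, and the others vanish. □

**Lemma 1** Let $s:\mathbb Z^3\to\mathbb Z^k$. Suppose that every $\Delta_vs(x)$ with $v\in V^*$ has the form $\varphi(m+\lambda(v),\alpha')-\varphi(m,\alpha)$. Then either $s(x)$ or $-s(-x)$ equals
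$$\text{const}+\varphi(\lambda(x)+m_0,\alpha(x))$$
for some $m_0\in\mathbb Z$ and some $\alpha:\mathbb Z^3\to\Sigma$.

**Proof** By Property 1, each edge $(x,x+e_i)$ has a *type* $m\in\mathbb Z/4$, a first letter and a last letter.

Consider a path from $x$ to $x+\mathbf 1$ that uses each of $e_1,e_2,e_3$ once. Two consecutive steps add up to a difference whose clock part is an arc of length 2, so their types differ by $\pm1$. All three steps add up to an arc $\{r,r+1,r+2\}$, which does not depend on the path. Hence the types along the path are $(r,r+1,r+2)$ or $(r+2,r+1,r)$. Call the path *increasing* or *decreasing* accordingly.

Two such paths with a common first or last edge have the same sense, so all six paths across a cube have the same sense. The path with steps $e_i,e_j,e_l$ from $x$ shares two edges with the path with steps $e_j,e_l,e_i$ from $x+e_i$. So the sense is the same for all cubes.

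Replacing $s(x)$ by $-s(-x)$ preserves the hypothesis and reverses the sense, so we may assume that all paths are increasing. Then the three edges leaving $x$ have a common type $r(x)$, and $r(x+e_i)=r(x)+1$. Thus $r(x)\equiv\lambda(x)+m_0$ for some $m_0$.

Let $i\ne j$. Let $\alpha'$ be the last letter of $(x-e_i,x)$ and $\alpha$ the first letter of $(x,x+e_j)$. Block $r(x)$ of $s(x+e_j)-s(x-e_i)$ equals $\alpha'+(\mathbf 1-\alpha)$. By the proof of Property 1 it also equals $\mathbf 1$. So $\alpha=\alpha'$.

These equalities link all six edges at $x$, which therefore name one letter $\alpha(x)$. The functions $s(x)$ and $\varphi(\lambda(x)+m_0,\alpha(x))$ now have the same differences on all unit edges. □

### 2.2 A programmable array

Consider arrays on $\mathbb Z^2$, with column index $i$ and row index $j$. Each entry has the fields
$$y_1,\ y_2,\ b,\ b',\ A,\ B,\ g\in\{0,1\},\qquad c\in\{0,\dots,7\},\qquad d\in\{1,\dots,6\},$$
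so it fits in 13 bits. The digit $d$ is an instruction. The digit 4 means *advance* and 3 means *check*. The digits $1,2,5,6$ are *tests*, one for each pair in $\{0,1\}^2$. The rules are as follows.

- **(R1)** The field $y_1$ depends only on $i$. The fields $y_2$ and $d$ depend only on $j$.
- **(R2)** If $d(j)\ne4$, then $y_2(j+1)\ne y_2(j)$.
- **(R3)** We have $b(i,j+1)=b'(i,j)=8b(i,j)-d(j)+c(i+1,j)-c(i,j)$. If $d(j)=4$, then $b(i,j)=y_1(i)$.
- **(R4)** If $d(j)=4$, then $A(i,j+1)=B(i,j)$. Otherwise $A(i,j+1)=A(i,j)$ and $B(i,j+1)=B(i,j)$.
- **(R5)** If $d(j)$ is a test, then $g(i+1,j+1)=1$ exactly when $g(i,j)=1$ and $(A,B)(i,j)$ is the tested pair. Otherwise $g(i+1,j+1)=1$. If $d(j)=3$, then $g(i,j)=0$.

Each rule is a conjunction of conditions on two entries at relative position $(1,0)$, $(0,1)$ or $(1,1)$.

**Definition 3** (Admissible array) Let $a=(a_1,a_2)\in[\frac13,\frac23]^2$. An *$a$-admissible array* is an array obeying (R1)–(R5), together with sequences $\theta_1,\theta_2:\mathbb Z\to[0,1]$ such that
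$$\theta_\nu(t+1)-\theta_\nu(t)=y_\nu(t)-a_\nu\qquad(\nu=1,2,\ t\in\mathbb Z).$$
It is *periodic* if the array and both sequences are periodic.

**Lemma 2** From a Wang tile set $W$ one can compute a rational $a\in[\frac13,\frac23]^2$ with the following property. An $a$-admissible array exists if and only if $W$ tiles the plane, and a periodic one exists if and only if $W$ tiles the plane periodically.

**Proof** Number the tiles $1,\dots,N$. Code tile $t$ by the horizontal word $110^t10^{N+1-t}$, of length $m=N+4$. Put $l=4m+1$. Call a binary pattern with $l$ columns and 2 rows *forbidden* if it does not occur in the code of any correctly matched array of tiles with 6 columns and 2 rows.

The factor $11$ occurs only at the start of a code word. Hence, in a binary array with no forbidden pattern, $11$ occurs exactly once every $m$ columns, in the same columns in all rows. Any two adjacent code words lie in a common $l\times2$ window. So the binary arrays with no forbidden pattern are exactly the translates of the codes of $W$-tilings, and periodic arrays correspond to periodic tilings.

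Form a word $\omega=\omega_0\cdots\omega_{T-1}$ as follows. Start with the digit 4. Then, for each forbidden pattern, append the $l$ tests of its columns from left to right, followed by the digit 3. Here a column is read as the pair (lower bit, upper bit). Since $l$ is odd and the all-ones pattern is forbidden, $T$ is odd and $T\ge3$. Extend $\omega$ periodically and put
$$a_1=\sum_{t\ge0}\omega_t8^{-t-1}\in\left(\tfrac12,\tfrac58\right),\qquad a_2=\frac{T+1}{2T}\in\left(\tfrac12,\tfrac23\right].$$

*From an array to a tiling.* Take an $a$-admissible array. The partial sums of $y_2-a_2$ are bounded and $a_2\ne\frac12$, so $y_2$ does not alternate on any half-line. By (R2), there are arbitrarily negative $j_0$ with $d(j_0)=4$.

In such a row, $b$ has mean $a_1$. By (R3), if $b$ has mean $x$ in row $j$, then it has mean $8x-d(j)$ in row $j+1$. All means lie in $[0,1]$, so
$$a_1=\sum_{t\ge0}d(j_0+t)8^{-t-1}.$$
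An octal expansion with digits in $\{1,\dots,6\}$ is unique. After a shift we therefore have $d(j)=\omega_j$ for all $j\in\mathbb Z$.

By (R4), the rows $qT+1,\dots,(q+1)T$ carry the same two binary sequences $A_q,B_q$, and $A_{q+1}=B_q$. By (R5), $g$ is identically 1 in the row where the tests of a forbidden pattern begin. In the row of the next check, $g(i+l,\cdot)=1$ exactly when that pattern occurs in $(A_q,B_q)$ starting at column $i$. The check excludes this. So the binary array with rows $A_q$ codes a $W$-tiling, which is periodic if the admissible array is.

*From a tiling to an array.* Given a $W$-tiling, put $d(j)=\omega_j$. Define $A$ and $B$ from its code as in the previous paragraph, and define $g$ by (R5). All checks are passed. With $x_j=\sum_{t\ge0}\omega_{j+t}8^{-t-1}$, put
$$b(i,j)=\lfloor(i+1)x_j\rfloor-\lfloor ix_j\rfloor,\qquad c(i,j)=\lfloor 8ix_j\rfloor-8\lfloor ix_j\rfloor .$$
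Also put $b'(i,j)=b(i,j+1)$ and $y_1(i)=b(i,0)$. Rule (R3) follows from $x_{j+1}=8x_j-d(j)$. Take $\theta_1(i)=1+\lfloor ia_1\rfloor-ia_1$.

Let $y_2$ have period $T$, with $y_2(1)\cdots y_2(T)=1010\cdots01$. Then (R2) holds. The partial sums of $y_2-a_2$ starting at $j=1$ have absolute value less than $\frac12$, and they vanish after $T$ steps. So $\theta_2(1)=\frac12$ gives a suitable $\theta_2$. All these data are periodic if the tiling is. □

### 2.3 Difference systems

A *rounding* of $\theta\in[0,1]^2$ is a vector $\beta$ with $\beta_\nu\in\{\lfloor\theta_\nu\rfloor,\lceil\theta_\nu\rceil\}$ for $\nu=1,2$.

**Definition 4** (Difference system) A *difference system* is a family of sets $F_v\subset\{0,1\}^k\times\{0,1\}^2$, $v\in V^*$. For a parameter $a\in[\frac13,\frac23]^2$, let $\widehat F_v$ be the set of vectors $(b,\theta-a)$ such that $\theta\in[0,1]^2$ and $(b,\beta)\in F_v$ for every rounding $\beta$ of $\theta$.

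A *solution* is a map $(s,S):\mathbb Z^3\to\mathbb Z^k\times\mathbb R^2$ with $\Delta_v(s,S)(x)\in\widehat F_v$ for all $x$ and all $v\in V^*$. We call it *periodic* if all these differences are periodic functions of $x$.

**Lemma 3** There is a difference system with $k=64$ such that, for every $a\in[\frac13,\frac23]^2$, it has a solution if and only if an $a$-admissible array exists. The same holds for periodic solutions and periodic admissible arrays.

**Proof** A letter of $\Sigma$ consists of an array entry and a *floor number* $\gamma\in\mathbb Z/3$. Thus $\kappa=15$ and $k=64$. Define relations $\mathcal R_v\subset\Sigma\times\Sigma$ as follows.

- For $v\in V^*$ with $v_3=0$, require equal floor numbers and the conditions of (R1)–(R5) for the relative position $(v_1,v_2)$.
- For $v=e_3$, require that the entry is unchanged and that $\gamma$ increases by 1.
- For the other $v$, require nothing.

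Let $F_v$ consist of all pairs $(\varphi(m+\lambda(v),\alpha')-\varphi(m,\alpha),\beta)$ with $m\in\mathbb Z$ and $(\alpha,\alpha')\in\mathcal R_v$, subject to two conditions that refer to the fields of $\alpha$:

1. If $\gamma=0$ and $v\in\{e_3,e_1+e_3,e_2+e_3\}$, then $\beta=(0,0)$.
2. If $\gamma=2$ and $v=e_\nu$ with $\nu\in\{1,2\}$, then $\beta_\nu=y_\nu$.

By Property 1, the first component of such a pair determines $\alpha$ and $\alpha'$. So in a solution, conditions 1 and 2 prescribe the corresponding coordinates of $\Delta_vS+a$ exactly. The remaining coordinates only have to lie in $[0,1]$.

Let $(s,S)$ be a solution. Then $x\mapsto-(s,S)(-x)$ is also a solution. By Lemma 1 we may assume that $s(x)=\text{const}+\varphi(\lambda(x)+m_0,\alpha(x))$. By Property 1, $(\alpha(x),\alpha(x+v))\in\mathcal R_v$. Hence the entries do not depend on $x_3$ and obey (R1)–(R5). After a translation, $\gamma\equiv x_3\pmod 3$.

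Condition 1 gives
$$S(i,j,1)=S(i+1,j,1)=S(i,j+1,1)=S(i,j,0)-a,$$
so $S$ is constant on the plane $x_3=1$. Put $\theta_\nu(t)=\Delta_{e_3}S_\nu(te_\nu+e_3)+a_\nu\in[0,1]$. Condition 2 gives
$$\theta_\nu(t+1)-\theta_\nu(t)=\Delta_{e_\nu}S_\nu(te_\nu+2e_3)=y_\nu(t)-a_\nu .$$
This is an admissible array. It is read off from the differences of $(s,S)$, so it is periodic if the solution is.

Conversely, take an admissible array. Let $\alpha(x)$ consist of its entry at $(x_1,x_2)$ and the floor number $x_3\bmod3$. Put $s(x)=\varphi(\lambda(x),\alpha(x))$. For $x_3=3q+\gamma$ with $\gamma\in\{0,1,2\}$, put
$$S_\nu(x)=(1-3a_\nu)q+\begin{cases}0,&\gamma=0,\\-a_\nu,&\gamma=1,\\ \theta_\nu(x_\nu)-2a_\nu,&\gamma=2.\end{cases}$$
If $v_3=0$, then $\Delta_vS_\nu(x)+a_\nu$ equals $y_\nu(x_\nu)$ when $\gamma=2$ and $v_\nu=1$, and equals $a_\nu$ otherwise. If $v_3=1$, it equals $0$, $\theta_\nu(x_\nu+v_\nu)$ or $1-\theta_\nu(x_\nu)$ for $\gamma=0,1,2$ respectively. So $(s,S)$ is a solution, and it is periodic if the admissible array is. □

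## 3 Building Blocks

Our polytope will be a tall prism with a concave roof and a symmetric floor. This section constructs the factors of its cross-section and the facets of its roof.

Let $Q$ be a bounded open convex polytope with $Q=-Q$. For $z\in2Q$, the set $Q(z)=Q\cap(Q+z)$ is open and nonempty. For a function $f$ on $Q$, let $\bar f(z)$ be the mean of $f$ over $Q(z)$.

**Definition 5** (Block) A *block* consists of such a polytope $Q$, a bounded measurable *weight* $f$ with $\int_Qf=0$, and finitely many affine functions $\ell$, called *caps*. Each cap has a *contact set* $Z(\ell)\subset2Q$ on which it vanishes. We require two conditions.

- **(B1)** $\ell(z)+\bar f(z)\ge0$ for every cap $\ell$ and every $z\in2Q$.
- **(B2)** Suppose that finitely many sets $Q(z_j)$ partition $Q$ up to a null set, and that $\ell_j(z_j)+\bar f(z_j)=0$ for some caps $\ell_j$. Then $z_j\in Z(\ell_j)$ for all $j$.

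Discarding some of the caps of a block leaves a block.

**Property 2** The product of two blocks is a block, with weight $f(\xi)+f'(\xi')$, caps $\ell(z)+\ell'(z')$ and contact sets $Z(\ell)\times Z(\ell')$.

**Proof** The sets $Q(z)\times Q'(z')$ are products, so the means of the two weights add. This gives (B1). In the situation of (B2), equality holds in each factor separately. Fix $j$. By Fubini's theorem there is $\xi'\in Q'(z_j')$ such that the sets $Q(z_i)$ with $\xi'\in Q'(z_i')$ partition $Q$ up to a null set. Hence $z_j\in Z(\ell_j)$. The second factor is symmetric. □

### 3.1 The interval

Let $I=(-\frac12,\frac12)$ and $a\in[\frac13,\frac23]$. Put $\Phi(t)=t(1-t)(t-a)$ and $f_a(\tau)=-\Phi'(\tau+\frac12)$. Then $\int_If_a=0$, and integration gives
$$\bar f_a(t)=t(t-a)\quad(0\le t<1),\qquad \bar f_a(t)=t(t+1-a)\quad(-1<t\le0).$$
For $c\in\{a,a-1\}$, put $\ell_c(t)=c(c-t)$. We claim that for $|t|<1$,
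$$\ell_c(t)+\bar f_a(t)\ge\tfrac14(t-c)^2,\qquad |\bar f_a(t)|\le\min(1,|t-c|).\tag{1}$$

If $tc\ge0$, then $\bar f_a(t)=t(t-c)$ and $\ell_c(t)+\bar f_a(t)=(t-c)^2$, which gives both claims. If $tc<0$, then $\ell_c(t)+\bar f_a(t)=(t-c)^2-|t|$. In this case $(t-c)^2\ge4|tc|\ge\frac43|t|$ and $|\bar f_a(t)|\le|t|\le|t-c|$. This proves (1).

Taking $a=\frac12$ gives the *interval block*. Its caps are $\ell_{\pm1/2}$, with contact sets $\{\pm\frac12\}$.

### 3.2 The hexagon

Let $H=\{x\in\mathbb R^3:x_1+x_2+x_3=0,\ |x_i|<1\}$. We use $(x_1,x_2)$ as coordinates in its plane, so $H$ has area 3. Its vertices are the six permutations of $(1,0,-1)$. Inner products are taken in $\mathbb R^3$.

**Lemma 4** The hexagon $H$ is a block, with weight $f(x)=|x_1|+|x_2|+|x_3|-\frac43$ and with one cap $\ell_u(z)=\frac13(2-\langle u,z\rangle)$ for each vertex $u$. The contact set of $\ell_u$ is $\{u\}$.

**Proof** We have $\sum|x_i|=2\max|x_i|$, and the gauge $\max|x_i|$ has mean $\frac23$ on $H$. So $\int_Hf=0$.

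By the symmetries of $H$, we may take $z=(p,q,-p-q)$ with $p\ge q\ge0$ and $p+q<2$. Then $\langle u,z\rangle\le2p+q$ for every vertex $u$. Put $R=H(z)$. For (B1) it suffices to prove that
$$D:=\int_R\Big(\sum_i|x_i|-\frac{2+2p+q}{3}\Big)\ge0 .$$

Put $A=2-p$ and $B=2-p-q$. The set $R$ is symmetric about $z/2$, so $x_1-x_3$ has mean $p+q/2$ on $R$. Also $\sum|x_i|\ge x_1-x_3+|x_2|+2x_1^-$, where $x_1^-=\max(0,-x_1)$. Hence
$$D\ge\int_R\Big(|x_2|-\frac{A+B}{6}\Big)+2\int_Rx_1^- .\tag{2}$$

Use the coordinates $\xi=1-x_1$ and $\eta=1+x_3$, so that $x_2=\xi-\eta$. Then $R$ is the part of the rectangle $R'=(0,A)\times(0,B)$ on which $q-1<\xi-\eta<1$. Direct integration gives
$$\int_{R'}\Big(|\xi-\eta|-\frac{A+B}{6}\Big)=\frac{B^3}{3}+\frac{AB(A-B)}{2}-\frac{AB(A+B)}6=\frac{Bq^2}{3}.$$

If $p\ge1$, then $R=R'$, and so $D\ge Bq^2/3$.

If $p<1$, put $\beta=1-p$, so that $B=1+\beta-q\ge2\beta$. Now $R$ is $R'$ with two right triangles of legs $\beta$ removed. The means of $|x_2|$ on these triangles are $1+\beta/3$ and $1-q+\beta/3$. So the first integral in (2) equals
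$$\frac{Bq^2}{3}-\frac{\beta^2(2-q)}{3}.$$
For $0<t<\beta$, the section $x_1=-t$ of $R$ has length $B-t$. So the second term in (2) equals $\beta^2(B-\frac23\beta)$. Adding the two terms, we obtain
$$3D\ge Bq^2+\beta^2(B-q)\ge B\big(q^2+\beta^2-\tfrac12\beta q\big)>0 .$$

This proves (B1). It also shows that $\ell_u(z)+\bar f(z)=0$ is possible only for $z=tu$ with $1\le t<2$.

In the situation of (B2), we can therefore write $z_j=t_ju_j$. If $t_j>1$, the closure of $H(z_j)$ misses the origin. So the pieces with $t_j=1$ cover a neighbourhood of the origin up to a null set. Each of them is the intersection of $H$ with a cone at the origin. For example,
$$H((1,0,-1))=\{x\in H:x_1>0>x_3\}.$$
They therefore cover all of $H$ up to a null set, and no piece has $t_j>1$. □

### 3.3 The cube with two dials

For $v\in V$ put $w_v=v-\frac12\mathbf 1$. Fix $a_1,a_2\in[\frac13,\frac23]$ and put $N=2^{23}$. Let $\chi$ be 8 times the indicator function of $(-\frac38,-\frac18)^3$. On $I^3\times I^2$ define the weight
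$$f(\xi,\tau)=N\sum_{i=1}^3f_{1/2}(\xi_i)+\chi(\xi)\big(f_{a_1}(\tau_1)+f_{a_2}(\tau_2)\big).$$
Write the offsets as $(\zeta,t)\in(-1,1)^3\times(-1,1)^2$. There are two kinds of caps.

- For each $v\in V^*$, take the cap $N\sum_i\ell_{(w_v)_i}(\zeta_i)$. Its contact set is $\{w_v\}\times(-1,1)^2$.
- For each $c\in\{a_1,a_1-1\}\times\{a_2,a_2-1\}$, take the cap $N\sum_i\ell_{-1/2}(\zeta_i)+\ell_{c_1}(t_1)+\ell_{c_2}(t_2)$. Its contact set is $\{(w_0,c)\}$.

The coordinates $t_1,t_2$ are the *dials*. They are pinned at the offset $w_0$ and free at the other seven offsets.

**Lemma 5** These data form a block.

**Proof** Clearly $\int f=0$. Let $\mu(\zeta)\in[0,8]$ be the mean of $\chi$ over $I^3(\zeta)$. Within sup-distance $\frac18$ of $w_0$ we have $\mu(\zeta)=\prod_i(2+2\zeta_i)^{-1}$. Within sup-distance $\frac18$ of any other $w_v$ we have $\mu=0$. Hence, with $C_0=512$,
$$|\mu(\zeta)-1|\le C_0|\zeta-w_0|,\qquad \mu(\zeta)\le C_0|\zeta-w_v|^2\quad(v\in V^*).$$

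The mean of the second term of $f$ is $\mu(\zeta)(\bar f_{a_1}(t_1)+\bar f_{a_2}(t_2))$. For a cap of the first kind, (1) gives
$$\ell+\bar f\ge(N/4-2C_0)|\zeta-w_v|^2 .$$
For a cap of the second kind, put $\varrho=|\zeta-w_0|$. Then (1) gives
$$\ell+\bar f\ge\frac N4\varrho^2+\sum_{\nu}\Big(\frac{(t_\nu-c_\nu)^2}{4}-C_0\varrho|t_\nu-c_\nu|\Big)\ge\Big(\frac N4-4C_0^2\Big)\varrho^2+\frac18|t-c|^2 .$$
Since $N>16C_0^2$, in both cases $\ell+\bar f\ge0$, with equality only on the contact set. This gives (B1) and (B2). □

## 4 A Convex Polytope

Fix $n=138+r$ with $r\ge0$. Let $(F_v)$ be the difference system of Lemma 3, with $k=64$, and let $a\in[\frac13,\frac23]^2$ be rational.

**The cross-section.** Take the product of the cube with two dials, $k+2$ hexagon blocks and $r$ interval blocks. Pair each dial with one of the last two hexagons, and write the product as
$$Q=I^3\times P,\qquad P=H^k\times(H\times I)^2\times I^r .$$
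Then $\dim Q=3+128+6+r=n-1$. We call $I^3$ the *base* and $P$ the *fibre*.

**The contacts.** For an integer point $u$ in the plane of $H$, put $\operatorname{cl}(u)=u_1-u_2\bmod 3$. The integer points of $2H$ are the origin, of class 0, and the six vertices. The vertices form a triple $U_0$ of class 1 and a triple $U_1=-U_0$ of class 2. Define subsets of $2P$ by
$$Z_0=U_0^k\times\prod_{\nu=1}^2\Big((U_0\times\{a_\nu\})\cup(U_1\times\{a_\nu-1\})\Big)\times\{\pm\tfrac12\}^r,$$
$$Z_v=\bigcup_{(b,\beta)\in F_v}\ \prod_{i=1}^kU_{b_i}\times\prod_{\nu=1}^2\big(U_{\beta_\nu}\times(-1,1)\big)\times\{\pm\tfrac12\}^r\qquad(v\in V^*).$$
Let $Z=\bigcup_{v\in V}\{w_v\}\times Z_v$. This set is a union of contact sets of the product block. Keep exactly those caps whose contact sets lie in $Z$, and let $h$ be their minimum. Then $h$ is concave and piecewise affine, and $h\le0$ on $Z$.

**The polytope.** Choose an integer $E$ that bounds the absolute value of the weight on $Q$ and of every cap on $2Q$, for all $a\in[\frac13,\frac23]^2$. Put $M=4E$ and
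$$C=\{(z,\eta):z\in2\overline Q,\ -M-h(-z)\le\eta\le M+h(z)\},$$
$$K(a)=\tfrac12C,\qquad \rho(a)=\frac{\operatorname{vol}K(a)}{M\operatorname{vol}Q}.$$
The body $K(a)$ is a centrally symmetric rational convex polytope. Both $K(a)$ and the rational number $\rho(a)$ are computable from $a$. A set $X$ is a packing for $K(a)$ if and only if no difference of two distinct points of $X$ lies in $\operatorname{int}C$.

**The fibre lattice.** Define
$$L_H=\{u\in\mathbb Z^2:\operatorname{cl}(u)=0\},\qquad L'=\{(u,t)\in\mathbb Z^2\times\mathbb Z:\operatorname{cl}(u)+t\equiv0 \bmod 3\},$$
and put $L=L_H^k\times (L')^2\times\mathbb Z^r$. The lattices $L_H$ and $L'$ have index 3, and they have no nonzero point in $2H$ and $2H\times2I$ respectively. Hence $P+L$ is a tiling. In particular, every translate of $L$ meets $2P$.

Fix $o\in Z_0$. Let $\Lambda=(\mathbb Z^2)^k\times(\mathbb Z^2\times\mathbb R)^2\times\mathbb Z^r$. Define a homomorphism
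$$\pi:\Lambda\to(\mathbb Z/3)^k\times(\mathbb R/3\mathbb Z)^2$$
by taking $\operatorname{cl}(u)$ in each of the first $k$ factors and $\operatorname{cl}(u)+t$ in each of the next two. It is surjective and has kernel $L$.

**Property 3**

(a) We have $Z_0=(o+L)\cap2P$, and $Z_0-Z_0$ generates $L$.

(b) Let $v\in V^*$. Then $(o+u+L)\cap2P\subset Z_v$ if and only if $u\in\Lambda$ and $\pi(u)$ is the reduction modulo 3 of an element of $\widehat F_v$.

**Proof** The set $(o+u+L)\cap2P$ is nonempty and is a product over the factors of $P$. It can lie in $Z_v$ only if $u\in\Lambda$, so assume this. Each factor $I$ contributes $\{\pm\frac12\}$.

In a factor $H$, the coset has class $1+b$, where $b$ is the corresponding coordinate of $\pi(u)$. It contributes $U_b$ if $b\in\{0,1\}$. Otherwise it contributes the origin, which is not allowed in $Z_v$.

In a factor $H\times I$, write the corresponding coordinate of $\pi(u)$ as $\theta-a_\nu$. The coset is then given by $\operatorname{cl}+t\equiv1+\theta\pmod 3$. Its part in $2H\times2I$ avoids $\{0\}\times2I$ exactly when $\theta$ is congruent to a number in $[0,1]$. For $\theta\in[0,1]$, this part consists of $U_0\times\{\theta\}$ if $\theta<1$, together with $U_1\times\{\theta-1\}$ if $\theta>0$. So the triples $U_\beta$ that occur are indexed by the roundings of $\theta$. This proves (b), and the case $u=0$ gives the first claim of (a).

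The differences of $U_0$ generate $L_H$. In a factor $H\times I$ there is also a difference with $t=1$, so the differences generate $L'$. The differences of $\{\pm\frac12\}$ generate $\mathbb Z$. This proves the second claim of (a). □

## 5 Proof of Theorems 2 and 3

**Proof** Write $K=K(a)$ and $\rho=\rho(a)$. We show that $\delta_T(K)\le\rho$, with equality if and only if the difference system has a solution. We also show that a periodic packing of density $\rho$ exists if and only if there is a periodic solution. Points of $\mathbb R^n$ are written as (base, fibre, height), or as $(z,\eta)$ with $\eta$ the height.

- **Every packing has density at most $\rho$.** Let $X$ be a packing and $p\in X$. Call $q\in X$ an *upper neighbour* of $p$ if $q-p=(z_q,\eta_q)$ with $z_q\in2Q$ and $0<\eta_q<M+2E$. In that case
$$\eta_q\ge M+h(z_q)\ge M-E .$$
The heights of two upper neighbours differ by less than $3E=M-E$. Their difference is not in $\operatorname{int}C$, so the sets $Q(z_q)$ are pairwise disjoint.

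  Let $Y$ be the part of $Q$ that these sets leave uncovered. Define $g_p=\eta_q$ on $Q(z_q)$ and $g_p=M+2E$ on $Y$. The *cell* of $p$ is
$$p+\{(\xi,\eta):\xi\in Q,\ 0\le\eta<g_p(\xi)\}.$$
Distinct cells are disjoint. Indeed, if two cells met, the higher of the two points would be an upper neighbour of the lower one. But the cell of the lower point stops where the cell of its upper neighbour starts.

  Let $e_X(p)$ be the volume of the cell minus $M\operatorname{vol}Q$. Since $\int_Qf=0$,
$$e_X(p)=\int_Q(g_p-M+f)=\sum_q\operatorname{vol}Q(z_q)\,\big(\eta_q-M+\bar f(z_q)\big)+\int_Y(2E+f).\tag{3}$$
By (B1), $\eta_q-M+\bar f(z_q)\ge h(z_q)+\bar f(z_q)\ge0$. Also $2E+f\ge E$. Hence $e_X(p)\ge0$. The cells are disjoint and uniformly bounded, so $\delta_T(K)\le\rho$.

- **A point of zero excess has only the prescribed contacts.** Suppose $e_X(p)=0$. By (3), the sets $Q(z_q)$ partition $Q$ up to a null set. Moreover, for each $q$ there is a retained cap $\ell$ with $\eta_q=M+\ell(z_q)$ and $\ell(z_q)+\bar f(z_q)=0$. By (B2), $z_q\in Z(\ell)$. So every upper neighbour has $z_q\in Z$ and $\eta_q=M$.

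- **If $\delta_T(K)=\rho$, there is a packing with no excess at all.** Since $C=-C$, the set $-X$ is a packing whenever $X$ is. Put $\varepsilon_X(p)=e_X(p)+e_{-X}(-p)$. Call a nonempty packing *perfect* if $\varepsilon_X$ vanishes identically. A periodic packing of density $\rho$ is perfect, by adding the volumes of the cells over one period.

  Now suppose only that $\delta_T(K)=\rho$. Adding the volumes of the cells shows that there are packings, and arbitrarily large cubes containing a positive density of their points, in which the average of $\varepsilon_X$ is as small as we wish. The function $\varepsilon_X$ is bounded, and a ball of radius $R$ contains boundedly many points of a packing. By averaging and translating, for every $R$ we obtain a packing $X_R\ni0$ with $\varepsilon_{X_R}<1/R$ at all its points within distance $R$ of the origin.

  A subsequence of the $X_R$ converges locally to a packing $X\ni0$. We can write
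$$e_X(p)=2E\operatorname{vol}Q-\sum_{q:\ \eta_q>0}\operatorname{vol}\big(Q\cap(Q+z_q)\big)\max(0,M+2E-\eta_q),$$
where the sum runs over all points of $X$ higher than $p$. The summand is continuous in $q-p$, and its nonzero terms have $q-p$ bounded and $\eta_q\ge M-E$. So the excess is continuous under local convergence, and $X$ is perfect.

- **A perfect packing consists of whole fibres.** Let $X$ be perfect and $p\in X$. An upper neighbour with base offset $w_v$ covers only points over the orthant of $I^3$ indexed by $v$. So $p$ has an upper neighbour with base offset $w_v$ for every $v\in V$.

  By Property 3(a), the sets $P(u)$, $u\in Z_0$, are disjoint, open and nonempty. All of them are therefore needed to cover the orthant $v=0$. Thus $p+(w_0,u,M)\in X$ for every $u\in Z_0$. The same argument for $-X$ gives $p-(w_0,u,M)\in X$.

  By Property 3(a) again, $X$ is invariant under $\{0\}\times L\times\{0\}$ and under $\pm(w_0,o,M)$. Every translate of $L$ meets $2P$. So two points of $X$ with the same base coordinate and the same height have fibre coordinates congruent modulo $L$, since otherwise a nonzero difference would lie in $\operatorname{int}C$.

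- **The shifts of the fibres form a solution.** Translate $X$ so that $0\in X$. Suppose that $X$ has a point with base coordinate $x$ and height 0. Passing to an upper neighbour with base offset $w_v$ and subtracting $(w_0,o,M)$ gives a point with base coordinate $x+v$ and height 0. Using $-X$, we also obtain one with base coordinate $x-v$. So for every $x\in\mathbb Z^3$ there is $\sigma(x)$, unique modulo $L$, with $(x,\sigma(x),0)\in X$.

  Let $v\in V^*$. For every $u\in o+\Delta_v\sigma(x)+L$, the point $(x,\sigma(x),0)+(w_v,u,M)$ lies in $X$. If $u\in2P$, it is an upper neighbour, so $u\in Z_v$. By Property 3(b), $\pi(\Delta_v\sigma(x))$ is the reduction of an element $\delta_v(x)\in\widehat F_v$. This element is unique, because each of its coordinates lies in $[0,1]$ or in $[-a_\nu,1-a_\nu]$.

  If $v,v',v+v'\in V^*$, the coordinates of
$$\delta_v(x)+\delta_{v'}(x+v)-\delta_{v+v'}(x)$$
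are multiples of 3 and lie in $(-3,3)$. So they vanish. In particular, the $\delta_{e_i}$ sum to zero around every unit square, and hence are the differences of a map $(s,S):\mathbb Z^3\to\mathbb Z^k\times\mathbb R^2$. The same identity gives $\Delta_v(s,S)=\delta_v$ for all $v\in V^*$. Thus $(s,S)$ is a solution.

  Suppose that $X$ is periodic. Then there are only finitely many sets $X_x=X-(x,\sigma(x),0)$. The set $X_x$ determines all $\delta_v(x)$ and all $X_{x\pm e_i}$. So $\mathbb Z^3$ acts on this finite family, a subgroup of finite index acts trivially, and the solution is periodic.

- **A solution gives a packing of density $\rho$.** Given a solution $(s,S)$, choose $\sigma(x)\in\Lambda$ with $\pi(\sigma(x))\equiv(s,S)(x)\pmod 3$. Put
$$X=\{(x+jw_0,\ \sigma(x)+jo+l,\ jM):x\in\mathbb Z^3,\ j\in\mathbb Z,\ l\in L\}.$$
The prisms $p+Q\times(0,M)$, $p\in X$, tile $\mathbb R^n$. In particular, two points of the same layer $j$ do not differ by a vector of $\operatorname{int}C$. Neither do points at least two layers apart, since $2M>M+E$.

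  A difference between consecutive layers has the form $(z,M)$. If $z\in2Q$, then for some $v\in V$ and $x\in\mathbb Z^3$ its base part is $w_v$ and its fibre part lies in $o+\Delta_v\sigma(x)+L$. By Property 3, $z\in Z$. So $h(z)\le0$ and $(z,M)\notin\operatorname{int}C$. Thus $X$ is a packing, and the tiling by prisms shows that its density is $\rho$.

  If the differences of $(s,S)$ have period $x_0$, then $X$ is invariant under $(x_0,\sigma(x_0)-\sigma(0),0)$. It is also invariant under $\{0\}\times L\times\{0\}$ and $(w_0,o,M)$. So a periodic solution gives a periodic packing.

Now let $W$ be a set of Wang tiles, and compute $a$ by Lemma 2. By Lemmas 2 and 3 and the steps above, $\delta_T(K(a))=\rho(a)$ if $W$ tiles the plane, and $\delta_T(K(a))<\rho(a)$ otherwise. Theorem 2 follows from Theorem 1.

For Theorem 3, fix a Wang tile set $W_0$ that tiles the plane but not periodically. Given $W$, form the union of $W$ and $W_0$ with disjoint sets of colours, and compute $a$ for this union. The union always tiles the plane, so $\delta_T(K(a))=\rho(a)$. Every tiling by the union uses only one of the two sets, so it tiles periodically if and only if $W$ does. Hence $K(a)$ has a periodic packing of density $\delta_T(K(a))$ if and only if $W$ tiles the plane periodically. Theorem 3 follows from Theorem 1. □

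## 6 Summary and Outlook

We have shown that, in every fixed dimension $n\ge138$, both the exact comparison of $\delta_T(K)$ with a rational number and the existence of a periodic densest packing are undecidable for a single convex polytope. In each dimension, all the instances belong to one family $K(a_1,a_2)$. It is defined by a fixed number of linear inequalities whose coefficients are polynomials of degree at most 2 in the two parameters. The modular ruler turns relative shifts of fibres into letters, the dials supply the program, and the blocks exclude all denser packings.

The number 138 has not been optimized. Most of it comes from storing a 15-bit letter in each of the four data blocks of the ruler. The least dimension in which the translative packing problem is undecidable remains open, and dimension 3 is the most interesting case. Our polytopes have large flat sides, so the argument also leaves open the corresponding question for strictly convex semialgebraic bodies.
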